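\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assum}[thm]{Assumption}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\Hom}{\operatorname{Hom}}
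\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\depth}{\operatorname{depth}}

\title[Stanley's conjecture on modules of covariants]{Abelianization of local cohomology and Stanley's conjecture on modules of covariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1979, Stanley conjectured that a module of covariants of a connected reductive group is Cohen--Macaulay whenever its character is critical. He proved this for tori, and Van den Bergh proved it for strongly critical characters of representations with a stable point. In this paper, we prove the conjecture in general.

The proof rests on a formula which recovers local cohomology along the nullcone of a reductive group from local cohomology along the nullcone of a maximal torus. The formula holds for every representation and every equivariant module. It also bounds the depth of an arbitrary module of covariants by the depths of finitely many toric modules, and compares coherent cohomology on abelian and non-abelian GIT quotients.
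\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\subsection{Overview and main results}
Let $G$ be a connected reductive group over $\CC$, let $V$ be a finite-dimensional representation, and put $R=\CC[V]$. For the irreducible representation $U_\lambda$ of highest weight $\lambda$, the \textit{module of covariants} is the $R^G$-module
\begin{align*}
M_\lambda:=\Hom_G(U_\lambda,R).
\end{align*}
The ring $R^G$ is Cohen--Macaulay by the Hochster--Roberts theorem~\cite{HR}, but $M_\lambda$ often is not. Stanley~\cite{St79} conjectured a sufficient condition, expressed through the weights of a maximal torus $T\subset G$.

We prove Stanley's conjecture for all $G$ and $V$. The main step is to show that the local cohomology of $M_\lambda$ can be computed from the action of $T$ by means of relative Lie algebra cohomology. As a second consequence, we obtain a lower bound for the depth of every $M_\lambda$, which gives the Cohen--Macaulay property also outside the range of the conjecture.

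\subsection{Background}
Let $x_1,\ldots,x_n$ be a basis of $V^\vee$ consisting of $T$-weight vectors, of weights $\gamma_1,\ldots,\gamma_n$. For $b\in\RR^n$, we set $\wt(b):=\sum_i b_i\gamma_i$. Inequalities between vectors are understood coordinatewise. Let $\Phi$ be the set of roots, and let $\chi_\lambda$ be the character of $U_\lambda$. We use the terminology of~\cite{St79,VdB91}.

\begin{defn}\label{def:critical}
A weight $\mu$ of $T$ is \textit{critical} if there is $a\in\RR^n$ with $a\leq0$ and $\wt(a)=\mu$ such that
\begin{align*}
b\in\ZZ^n,\quad \wt(b)=\mu,\quad b\geq a\quad\Longrightarrow\quad b\geq0.
\end{align*}
We call $a$ a \textit{witness} for $\mu$. The weight $\mu$ is \textit{strongly critical} if it lies in
\begin{align*}
\Sigma:=\{\wt(a): a\in(-1,0]^n\}.
\end{align*}
The character $\chi_\lambda$ is \textit{(strongly) critical} if so is every weight with non-zero coefficient in
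\begin{align}\label{intro:virtual}
\chi_\lambda\cdot\prod_{\alpha\in\Phi}(1-e^{\alpha}).
\end{align}
\end{defn}

A strongly critical weight is critical. Stanley's conjecture asserts that $M_\lambda$ is Cohen--Macaulay if $\chi_\lambda$ is critical.

The case of a torus is due to Stanley~\cite{St79,St82}, and the local cohomology of all toric modules of covariants is computed in~\cite{St82,VdB93}. For non-abelian groups, the main result is the theorem of Van den Bergh~\cite{VdB91}: the module $M_\lambda$ is Cohen--Macaulay if $\chi_\lambda$ is strongly critical and $V$ has a \textit{stable point}, that is, a point with closed orbit and finite stabilizer. This already covers a large part of the conjecture. It leaves open the representations without a stable point, and the critical characters which are not strongly critical. Van den Bergh's theorem is also an ingredient in the construction of non-commutative crepant resolutions in~\cite{SvdB}.

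In~\cite{VdB99}, the local cohomology of $M_\lambda$ is computed by means of $\cD$-modules, under a further condition on the weights of $V$. Other results on the Cohen--Macaulay property are given in~\cite{Brion93}. It is classified for systems of binary forms in~\cite{VdB94,Broer}, and for sums of standard representations of $\mathrm{SL}_r$ in~\cite{RWW}.

\subsection{Stanley's conjecture}
Our first result removes both remaining restrictions.

\begin{thm}\emph{(Theorem~\ref{thm:stanley})}\label{intro:thm1}
Let $G$ be a connected reductive group and $V$ any finite-dimensional representation of $G$. If $\chi_\lambda$ is critical, then $M_\lambda$ is a Cohen--Macaulay $R^G$-module.
\end{thm}

Here the zero module counts as Cohen--Macaulay. Nothing is assumed about the weights which cancel in the product~(\ref{intro:virtual}).

\subsection{Comparison with the maximal torus}
The product in~(\ref{intro:virtual}) comes from the Weyl integration formula. It is also the Euler characteristic of $\bigwedge^\bullet(\fg/\ft)$, and we show that this complex governs the individual local cohomology groups.

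Let $\cN_T\subset\cN_G\subset V$ be the nullcones of $T$ and $G$, let $W$ be the Weyl group, and let $m$ be the number of positive roots. The subset $\cN_T$ is not $G$-stable in general. Nevertheless the Lie algebra $\fg$ acts on local cohomology along $\cN_T$, and so does the normalizer of $T$.

\begin{thm}\emph{(Theorem~\ref{thm:ab})}\label{intro:thm2}
For every $G$-equivariant $R$-module $M$, there are natural isomorphisms
\begin{align*}
H^i_{\cN_G}(M)^G\cong H^{i+2m}\bigl(\fg,T;\mathrm{R}\Gamma_{\cN_T}(M)\bigr)^{\sgn},
\end{align*}
where $(-)^{\sgn}$ is the part on which $W$ acts by the sign character.
\end{thm}

There is a parallel statement for coherent sheaves on projective GIT quotients, see Corollary~\ref{cor:proj}. It refines the comparison of Euler characteristics which belongs to the abelianization theory of Ellingsrud--Str{\o}mme~\cite{ES}, Brion~\cite{Brion91} and Martin~\cite{Martin}.

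Let $R_\mu\subset R$ be the weight space of weight $\mu$, regarded as an $R^T$-module, and let $\rho$ be half the sum of the positive roots. Theorem~\ref{intro:thm2} leads to the following bound.

\begin{thm}\emph{(Theorem~\ref{thm:depth})}\label{intro:thm3}
For every dominant weight $\lambda$, we have
\begin{align*}
\depth M_\lambda\geq\min_{w\in W}\bigl(\depth R_{\lambda+\rho-w\rho}+\ell(w)\bigr)-2m.
\end{align*}
In particular, if $V$ has a stable point and all the modules $R_{\lambda+\rho-w\rho}$ are Cohen--Macaulay, then $M_\lambda$ is Cohen--Macaulay.
\end{thm}

The spectral sequences in~\cite{VdB91,VdB99} also relate $G$ to $T$. They are built from the individual attracting subspaces of cocharacters and their parabolic subgroups. Theorem~\ref{intro:thm3} involves only the toric modules themselves. For sums of standard representations of $\mathrm{SL}_r$, it detects exactly the Cohen--Macaulay modules of covariants, see Section~\ref{sec:examples}.

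The proof of Theorem~\ref{intro:thm2} reduces to a topological statement. For a point $x\in\cN_G$, consider the open subset of $G/T$ on which $g^{-1}x$ is $T$-semistable. We show that the sign character does not occur in its cohomology, by induction on the rank using the instability stratification. For Theorem~\ref{intro:thm1}, we first treat strongly critical characters, where a single simple $\cD$-module contributes to the formula. We then show that a critical character becomes strongly critical after a twist which does not change the module of covariants.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} contains the facts we need on relative Lie algebra cohomology and optimal cocharacters. In Section~\ref{sec:ab}, we prove Theorems~\ref{intro:thm2} and~\ref{intro:thm3}. In Section~\ref{sec:stanley}, we prove Theorem~\ref{intro:thm1}. Two families of examples are discussed in Section~\ref{sec:examples}.

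\subsection{Notation and conventions}
\subsubsection*{Groups and weights}
We fix a Borel subgroup $B\supset T$ with Lie algebra $\fb=\ft\oplus\fn$. The roots of $\fn$ form the set $\Phi^+$, and $\Pi\subset\Phi^+$ is the set of simple roots. We write $N$ for the normalizer of $T$, $\ell$ for the length function on $W=N/T$, and $w_0$ for the longest element. The enveloping algebra is denoted by $\cU(-)$. All representations of algebraic groups are rational, but they may be infinite-dimensional.

The standard basis of $\ZZ^n$ is $e_1,\ldots,e_n$, and $\mathbf{1}=\sum_ie_i$. The notation $b<0$ means that all coordinates of $b$ are negative, and similarly for $b>0$. Since $W$ permutes the weights $\gamma_i$ with their multiplicities, both $\Sigma$ and the set of critical weights are $W$-stable.

\subsubsection*{Local cohomology}
For $H=G$ or $T$, let $\fm_H\subset R^H$ be the ideal of invariants without constant term. Its zero set in $V$ is the nullcone $\cN_H$. For an $H$-equivariant $R$-module $M$, we have $H^i_{\cN_H}(M)^H=H^i_{\fm_H}(M^H)$. In particular,
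\begin{align*}
H^i_{\fm_G}(M_\lambda)=H^i_{\cN_G}(U_\lambda^\vee\otimes R)^G,\quad
H^i_{\fm_T}(R_\mu)=H^i_{\cN_T}(R)_\mu.
\end{align*}
The depth of a finitely generated graded $R^H$-module is the smallest degree in which its local cohomology at $\fm_H$ is non-zero, with $\depth0=\infty$. The module is Cohen--Macaulay if and only if there is at most one such degree.

Singular cohomology is taken with complex coefficients.

\section{Lie algebra cohomology and optimal cocharacters}\label{sec:prelim}
In this section, we set up the complexes in Theorem~\ref{intro:thm2} and recall the results on instability used in its proof.

\subsection{Relative Lie algebra cohomology}
A \textit{$(\fg,N)$-module} is a representation $Q$ of $N$ together with an $N$-equivariant action of $\fg$ which extends the induced action of $\ft$. One defines $(\fg,T)$-modules in the same way. The relative Chevalley--Eilenberg complex
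\begin{align*}
C^p(Q):=\Hom_T\bigl({\textstyle\bigwedge^p}(\fg/\ft),Q\bigr),\quad 0\leq p\leq2m,
\end{align*}
has cohomology $H^*(\fg,T;Q)$, see~\cite[Chapter~I]{BW}. For a $(\fg,N)$-module, the group $W$ acts on this complex, and we set
\begin{align*}
\sA(Q):=C^\bullet(Q)^{\sgn}.
\end{align*}
For a bounded complex $Q^\bullet$, we take the total complex. Each $C^p$ is an exact functor, so there is a spectral sequence converging to $H^{p+q}(\sA(Q^\bullet))$ with
\begin{align}\label{ss}
E_1^{p,q}=C^p(H^q(Q^\bullet))^{\sgn},\quad
E_2^{p,q}=H^p(\fg,T;H^q(Q^\bullet))^{\sgn}.
\end{align}
In particular, $\sA$ preserves quasi-isomorphisms.

The variety $G/T$ is smooth and affine of dimension $2m$, and $W$ acts on it by right translation. We use the following two classical facts.
\begin{itemize}
\item Let $Y\subset G/T$ be an affine open subset with preimage $\widehat Y\subset G$, and let $\fg$ and $T$ act on $\CC[\widehat Y]$ by right translation. Then $C^\bullet(\CC[\widehat Y])$ is the algebraic de Rham complex of $Y$. This identification is $W$-equivariant if $Y$ is $W$-stable.
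\item The $W$-module $H^*(G/T)$ is the regular representation. Its sign part is the top non-zero group $H^{2m}(G/T)$.
\end{itemize}

Let $M$ be a $G$-equivariant $R$-module and $f\in R^N$. The action of $\fg$ extends to the localization $M_f$ by the Leibniz rule, making it a $(\fg,N)$-module. Define $\widetilde f\in\CC[G]\otimes R$ by
\begin{align*}
\widetilde f(g,x):=f(g^{-1}x).
\end{align*}
On $(\CC[G]\otimes M)_{\widetilde f}$, we let $G$ act diagonally, by left translation on the first factor. We let $(\fg,N)$ act by right translation on the first factor alone. These actions commute, and the second one is $R$-linear.

\begin{lemma}\label{lem:untwist}
There is an isomorphism of $(\fg,N)$-modules
\begin{align*}
\bigl((\CC[G]\otimes M)_{\widetilde f}\bigr)^G\cong M_f,
\end{align*}
natural in $M$ and compatible with further localization.
\end{lemma}
\begin{proof}
Regard elements of $\CC[G]\otimes M$ as regular maps $\phi\colon G\to M$, and consider the automorphism sending $\phi$ to $\psi(g)=g^{-1}\phi(g)$. It carries multiplication by $\widetilde f$ to multiplication by $1\otimes f$. It carries the diagonal action of $G$ to left translation on the first factor, and right translation by $h$ to the operator $\psi(g)\mapsto h\psi(gh)$. After localization, the $G$-invariants are therefore the constant maps $G\to M_f$, with the given action of $(\fg,N)$.
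\end{proof}

\begin{lemma}\label{lem:rational}
For a representation $Q$ of $G$, there is a natural $W$-equivariant isomorphism
\begin{align*}
H^*(\fg,T;Q)\cong H^*(G/T)\otimes Q^G.
\end{align*}
For a bounded complex $Q^\bullet$ of representations of $G$, we have
\begin{align*}
H^{i+2m}(\sA(Q^\bullet))\cong H^i(Q^\bullet)^G.
\end{align*}
\end{lemma}
\begin{proof}
Lemma~\ref{lem:untwist} with $V=0$ and $f=1$ gives $C^\bullet(Q)=(C^\bullet(\CC[G])\otimes Q)^G$. Taking $G$-invariants is exact, and the connected group $G$ acts trivially on $H^*(G/T)$. This proves the first assertion. For the second, the $E_2$-page of~(\ref{ss}) is concentrated in the column $p=2m$.
\end{proof}

The next lemma shows that only finitely many weight spaces of $Q$ matter.

\begin{lemma}\label{lem:BGG}
Let $Q$ be a $(\fg,T)$-module with $H^p(\fg,T;U_\lambda^\vee\otimes Q)\neq0$. Then there are $w,w'\in W$ such that
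\begin{align*}
\ell(w)+\ell(w')=p,\quad Q_{w(\lambda+\rho)-w'\rho}\neq0.
\end{align*}
\end{lemma}
\begin{proof}
The group in question is $\Ext^p(U_\lambda,Q)$ in the category of $(\fg,T)$-modules. The Bernstein--Gelfand--Gelfand resolution~\cite{BGG} of $U_\lambda$ has $j$-th term
\begin{align*}
\bigoplus_{\ell(w)=j}\Delta(w(\lambda+\rho)-\rho),\quad \Delta(\mu):=\cU(\fg)\otimes_{\cU(\fb)}\CC_\mu.
\end{align*}
The minimal $T$-graded free resolution of $\CC$ over $\cU(\fn)$ has $k$-th term $\cU(\fn)\otimes H_k(\fn,\CC)$. By Kostant's theorem~\cite{Kostant}, the weights of $H_k(\fn,\CC)$ are $\rho-w'\rho$ with $\ell(w')=k$. Twisting by $\mu$ and inducing from $\fb$ to $\fg$, we obtain a resolution of $\Delta(\mu)$ with $k$-th term
\begin{align*}
\bigoplus_{\ell(w')=k}\cU(\fg)\otimes_{\cU(\ft)}\CC_{\mu+\rho-w'\rho}.
\end{align*}
These modules are projective, since they represent the functors of taking weight spaces. Hence $\Ext^k(\Delta(\mu),Q)$ is a subquotient of $\bigoplus_{\ell(w')=k}Q_{\mu+\rho-w'\rho}$. If $\Ext^p(U_\lambda,Q)\neq0$, this group is non-zero for some $\mu=w(\lambda+\rho)-\rho$ and $k=p-\ell(w)$.
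\end{proof}

\subsection{\v{C}ech complexes}
Choose homogeneous elements $f_1,\ldots,f_s$ of positive degree which generate the algebra $R^N$. Since $R^T$ is finite over $R^N$, their common zero set is $\cN_T$. For a $G$-equivariant $R$-module $M$, put
\begin{align*}
\check C_T(M):=\Bigl(\bigoplus_iM_{f_i}\to\bigoplus_{i<j}M_{f_if_j}\to\cdots\Bigr),\quad
\Gamma_T(M):=\bigl(M\to\check C_T(M)\bigr),
\end{align*}
both starting in degree zero. These are bounded complexes of $(\fg,N)$-modules. They compute $H^*(V\setminus\cN_T,M)$ and $H^*_{\cN_T}(M)$ respectively, and there is an exact sequence
\begin{align}\label{cech}
0\to\check C_T(M)[-1]\to\Gamma_T(M)\to M\to0.
\end{align}
Using generators of $R^G$ instead, we define $\check C_G(M)$ and $\Gamma_G(M)$, which are complexes of $G$-equivariant $R$-modules. All four functors are exact, and we apply them to bounded complexes by totalization.

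\subsection{Optimal cocharacters}
Fix a $W$-invariant positive definite rational quadratic form on the space of rational cocharacters of $T$. It defines a conjugation-invariant norm $\lVert\beta\rVert$ for all rational cocharacters $\beta$ of $G$.

Let $V^{\beta\geq1}$ and $V^{\beta=1}$ be the sums of the weight spaces of $\beta$ with the indicated weights. Let $P_\beta=P_\beta^{\mathrm{u}}\rtimes L_\beta$ be the parabolic subgroup whose Lie algebra has non-negative $\beta$-weights, where $L_\beta$ is the centralizer of $\beta$. The subspace $V^{\beta\geq1}$ is $P_\beta$-stable, and the projection
\begin{align*}
V^{\beta\geq1}\to V^{\beta=1},\quad y\mapsto\overline y,
\end{align*}
is $P_\beta^{\mathrm{u}}$-invariant and $L_\beta$-equivariant.

Suppose that $\beta\neq0$ takes values in $T$. Let $T'_\beta\subset T$ be the subtorus orthogonal to $\beta$, and let $L'_\beta$ be generated by $T'_\beta$ and the derived group of $L_\beta$. Then $L'_\beta$ is connected reductive with maximal torus $T'_\beta$, and its Weyl group is the stabilizer $W_\beta$ of $\beta$. Moreover $L'_\beta/T'_\beta=L_\beta/T$.

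For $0\neq x\in\cN_G$, a rational cocharacter $\beta$ is \textit{$G$-optimal for $x$} if it has the smallest norm among those with $x\in V^{\beta\geq1}$. Part~(i) below is due to Kempf, and part~(ii) to Kirwan and Ness.

\begin{thm}\emph{(\cite{Kempf,Kirwan,Ness}, see also~\cite[Section~5]{PV})}\label{thm:Kempf}
Let $0\neq x\in\cN_G$.
\begin{enumerate}
\item[(i)] A $G$-optimal rational cocharacter $\beta$ exists. The $G$-optimal ones are exactly the conjugates of $\beta$ by $P_\beta$.
\item[(ii)] Let $\beta$ be a rational cocharacter of $T$ with $x\in V^{\beta\geq1}$. Then $\beta$ is $G$-optimal for $x$ if and only if $\overline x$ lies outside the nullcone of $L'_\beta$ in $V^{\beta=1}$.
\end{enumerate}
\end{thm}

We apply this to the group $T$. Each $0\neq y\in\cN_T$ has a unique $T$-optimal rational cocharacter, which depends only on the set of weights occurring in $y$. We obtain a finite stratification
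\begin{align}\label{strata}
\cN_T\setminus\{0\}=\bigsqcup_\beta S_\beta,\quad
S_\beta=\{y\in V^{\beta\geq1}:\overline y\notin\cN_{T'_\beta}\}.
\end{align}
Every non-zero point of $V^{\beta\geq1}\setminus S_\beta$ lies in a stratum of strictly smaller norm. Hence the union of the strata of norm at most $c$ is closed in $V\setminus\{0\}$, and each stratum of norm $c$ is open and closed in the union of the strata of norm $c$.

\section{Abelianization of local cohomology}\label{sec:ab}
In this section, we prove a vanishing result for open subsets of $G/T$, and deduce Theorems~\ref{intro:thm2} and~\ref{intro:thm3} from it.

\subsection{The locus of semistable tori}
For $x\in V$, consider the $W$-stable open subset
\begin{align*}
Y_x:=\{gT\in G/T: g^{-1}x\notin\cN_T\}.
\end{align*}
Comparing the instability strata of $G$ and $T$ through the sign character goes back to~\cite{ES,Brion91}. Here we do this along a single orbit.

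\begin{prop}\label{prop:top}
If $x\in\cN_G$, then $H^*(Y_x)^{\sgn}=0$.
\end{prop}
\begin{proof}
By Poincar\'e duality, it is equivalent to prove $H_c^*(Y_x)^{\sgn}=0$. We argue by induction on $\dim T$, for all pairs $(G,V)$. If $x=0$, then $Y_x$ is empty. This includes the case $\dim T=0$, so we assume $x\neq0$.

Let $c_0$ be the norm of a $G$-optimal rational cocharacter for $x$. Using~(\ref{strata}), we stratify the complement of $Y_x$ by
\begin{align*}
D_\beta:=\{gT:g^{-1}x\in S_\beta\},\quad D_c:=\bigsqcup_{\lVert\beta\rVert=c}D_\beta.
\end{align*}
The set $D_c$ is empty for $c<c_0$, and $\bigcup_{c'\leq c}D_{c'}$ is closed in $G/T$. The group $W$ permutes the sets $D_\beta$ according to its action on cocharacters. Therefore
\begin{align}\label{induced}
H_c^*(D_c)^{\sgn}\cong\bigoplus_\beta H_c^*(D_\beta)^{\sgn}.
\end{align}
Here $\beta$ runs over representatives of the $W$-orbits of norm $c$, and the sign part on the right is taken for $W_\beta$.

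\smallskip
\textit{The strata with $c>c_0$.}
Let $\lVert\beta\rVert>c_0$, and consider the $W_\beta$-invariant projection
\begin{align*}
\pi\colon D_\beta\to G/P_\beta.
\end{align*}
The fiber over $gP_\beta$ is empty unless $y=g^{-1}x$ lies in $V^{\beta\geq1}$. Suppose that it does. For $u\in P_\beta^{\mathrm{u}}$ and $l\in L'_\beta$, the projection of $(ul)^{-1}y$ to $V^{\beta=1}$ is $l^{-1}\overline y$. By~(\ref{strata}), the fiber is thus $W_\beta$-equivariantly isomorphic to
\begin{align*}
P_\beta^{\mathrm{u}}\times Y_{\overline y}\subset P_\beta^{\mathrm{u}}\times L'_\beta/T'_\beta,
\end{align*}
where $Y_{\overline y}$ is defined for the pair $(L'_\beta,V^{\beta=1})$.

Since $\beta$ is not $G$-optimal for $y$, Theorem~\ref{thm:Kempf}~(ii) shows that $\overline y$ lies in the nullcone of $L'_\beta$. By the induction hypothesis, the compactly supported cohomology of the fiber has no sign part. So the direct summand $(\mathrm{R}\pi_!\CC)^{\sgn}$ has zero stalks, and $H_c^*(D_\beta)^{\sgn}=0$. By~(\ref{induced}), we obtain
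\begin{align}\label{van:high}
H_c^*(D_c)^{\sgn}=0\quad(c>c_0).
\end{align}

\smallskip
\textit{The closed stratum.}
Replacing $x$ by a $G$-translate, we may assume that it has a $G$-optimal rational cocharacter $\beta$ in $T$. For $\lVert\beta'\rVert=c_0$, we have $gT\in D_{\beta'}$ if and only if $g\beta'g^{-1}$ is $G$-optimal for $x$. By Theorem~\ref{thm:Kempf}~(i), such a $\beta'$ is conjugate to $\beta$ under $G$, hence under $W$, and $D_\beta=P_\beta/T$. By~(\ref{induced}), restriction to $D_{c_0}$ is identified on sign parts with
\begin{align}\label{restr}
H_c^*(G/T)^{\sgn}\to H_c^*(P_\beta/T)^{\sgn}.
\end{align}

By Poincar\'e duality, the source of~(\ref{restr}) is the one-dimensional space $H_c^{2m}(G/T)$. As $P_\beta/T=P_\beta^{\mathrm{u}}\times L_\beta/T$, the target is likewise the one-dimensional space $H_c^{2m}(P_\beta/T)$. Choose a Borel subgroup $B'$ with $T\subset B'\subset P_\beta$. The map $G/T\to G/B'$ is an $\mathbb{A}^m$-bundle over a compact connected base. Hence restriction to the fiber $B'/T$ is an isomorphism on $H_c^{2m}$. It factors through~(\ref{restr}), so~(\ref{restr}) is an isomorphism.

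It follows that $H_c^*((G/T)\setminus D_{c_0})^{\sgn}=0$. We now remove the remaining $D_c$ in increasing order of $c$. The long exact sequences and~(\ref{van:high}) give $H_c^*(Y_x)^{\sgn}=0$.
\end{proof}

\subsection{The comparison theorem}
We first translate Proposition~\ref{prop:top} into a statement on modules.

\begin{prop}\label{prop:acyclic}
Let $M^\bullet$ be a bounded complex of $G$-equivariant $R$-modules whose cohomology is supported on $\cN_G$. Then $\sA(\check C_T(M^\bullet))$ is acyclic.
\end{prop}
\begin{proof}
By exactness, we may assume that $M^\bullet$ is a single module $M$ supported on $\cN_G$. Form the \v{C}ech complex of $\CC[G]\otimes R$ with respect to $\widetilde f_1,\ldots,\widetilde f_s$, and let $K$ be the result of applying $\sA$ to it. Then $K$ is a bounded complex of $G$-equivariant $R$-modules. Its terms are flat over $R$, being direct summands of sums of localizations of $\CC[G]\otimes R$. By Lemma~\ref{lem:untwist}, we have
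\begin{align*}
\sA(\check C_T(M))\cong(K\otimes_RM)^G.
\end{align*}
So it suffices to show that $K\otimes_RM$ is acyclic.

Let $\mathfrak p\subset R$ be a prime containing $\fm_G$, and let $k$ be an algebraic closure of its residue field $\kappa(\mathfrak p)$. The corresponding point $x\in V(k)$ lies in the nullcone of $G_k$. The complex $K\otimes_Rk$ is the sign part of the \v{C}ech--de Rham complex of $Y_x\subset(G/T)_k$, for the cover by the affine open sets $\{f_i(g^{-1}x)\neq0\}$. The field $k$ is abstractly isomorphic to $\CC$. Hence Proposition~\ref{prop:top} and the comparison of de Rham and singular cohomology~\cite{Groth} show that $K\otimes_Rk$ is acyclic. Therefore $K\otimes_R\kappa(\mathfrak p)$ is acyclic.

We claim that $K\otimes_RR/\mathfrak p$ is acyclic for all primes $\mathfrak p\supset\fm_G$. Otherwise, take $\mathfrak p$ maximal among the counterexamples. For $h\in R\setminus\mathfrak p$, the module $R/(\mathfrak p,h)$ has a finite filtration with quotients $R/\mathfrak q$, where $\mathfrak q\supsetneq\mathfrak p$. So $h$ acts bijectively on $H^*(K\otimes_RR/\mathfrak p)$. This cohomology then equals its localization $H^*(K\otimes_R\kappa(\mathfrak p))=0$, a contradiction.

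Finally, $M$ is a filtered union of finite extensions of such modules $R/\mathfrak p$. Hence $K\otimes_RM$ is acyclic.
\end{proof}

We can now prove the precise form of Theorem~\ref{intro:thm2}.

\begin{thm}\label{thm:ab}
For a $G$-equivariant $R$-module $M$, there are natural $R^G$-linear isomorphisms
\begin{align*}
H^i_{\cN_G}(M)^G&\cong H^{i+2m}(\sA(\Gamma_T(M))),\\
H^i(V\setminus\cN_G,M)^G&\cong H^{i+2m}(\sA(\check C_T(M))).
\end{align*}
They preserve the grading if $M$ is graded.
\end{thm}
\begin{proof}
Consider the maps of complexes of $(\fg,N)$-modules
\begin{align*}
\Gamma_T(M)\leftarrow\Gamma_T\Gamma_G(M)\to\Gamma_G(M),\quad
\check C_G(M)\to\check C_T\check C_G(M)\leftarrow\check C_T(M).
\end{align*}
By~(\ref{cech}) and its analogue for $G$, in each diagram the cone of the left arrow is quasi-isomorphic to a shift of $\Gamma_T\check C_G(M)$. This complex is acyclic, since $\cN_T\subset\cN_G$. In each diagram the cone of the right arrow is quasi-isomorphic to a shift of $\check C_T\Gamma_G(M)$. It becomes acyclic after applying $\sA$, by Proposition~\ref{prop:acyclic}. Thus $\sA$ turns all four arrows into quasi-isomorphisms. We conclude by applying Lemma~\ref{lem:rational} to $\Gamma_G(M)$ and $\check C_G(M)$.
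\end{proof}

\subsection{Depth of modules of covariants}
We write
\begin{align*}
\cH^q:=H^q_{\cN_T}(R).
\end{align*}
Theorem~\ref{thm:ab} for $M=U_\lambda^\vee\otimes R$, together with~(\ref{ss}), gives a spectral sequence
\begin{align}\label{ss:cov}
E_2^{p,q}=H^p(\fg,T;U_\lambda^\vee\otimes\cH^q)^{\sgn}\Longrightarrow H^{p+q-2m}_{\fm_G}(M_\lambda).
\end{align}

\begin{thm}\label{thm:depth}
For every dominant weight $\lambda$, we have
\begin{align*}
\depth M_\lambda\geq\min_{v\in W}\bigl(\depth R_{\lambda+\rho-v\rho}+\ell(v)\bigr)-2m.
\end{align*}
If $V$ has a stable point and all $R_{\lambda+\rho-v\rho}$ are Cohen--Macaulay, then so is $M_\lambda$.
\end{thm}
\begin{proof}
Suppose that $E_2^{p,q}\neq0$ in~(\ref{ss:cov}). By Lemma~\ref{lem:BGG}, the module $\cH^q$ has a weight $w(\lambda+\rho)-w'\rho$ with $\ell(w)+\ell(w')=p$. Put $v=w^{-1}w'$, so that $\ell(v)\leq p$. The set of weights of $\cH^q$ is $W$-stable, hence
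\begin{align*}
H^q_{\fm_T}(R_{\lambda+\rho-v\rho})\neq0.
\end{align*}
Thus $p+q\geq\ell(v)+\depth R_{\lambda+\rho-v\rho}$, which proves the inequality.

A stable point for $G$ is stable for $T$ by the Hilbert--Mumford criterion. If one exists, we therefore have $\dim R^T-2m=n-\dim G=\dim R^G$. Each $R_\mu$ is torsion-free over $R^T$, so a Cohen--Macaulay $R_\mu$ has depth at least $\dim R^T$. The inequality then gives $\depth M_\lambda\geq\dim R^G$.
\end{proof}

\subsection{Projective GIT quotients}
Let $X\subset\mathbb{P}(V)$ be a $G$-stable closed subscheme, and let $X_G^{\mathrm{ss}}\subset X_T^{\mathrm{ss}}$ be its semistable loci. The next result is not needed for Theorem~\ref{intro:thm1}. It allows both singularities and strictly semistable points.

\begin{cor}\label{cor:proj}
For a $G$-equivariant quasi-coherent sheaf $\cF$ on $X$, there is a spectral sequence
\begin{align*}
E_1^{p,q}=\Hom_T\bigl({\textstyle\bigwedge^p}(\fg/\ft),H^q(X_T^{\mathrm{ss}},\cF)\bigr)^{\sgn}
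\Longrightarrow H^{p+q-2m}(X_G^{\mathrm{ss}},\cF)^G.
\end{align*}
\end{cor}
\begin{proof}
Apply the second isomorphism in Theorem~\ref{thm:ab} to $M=\bigoplus_jH^0(X,\cF(j))$, take the part of degree zero, and use~(\ref{ss}).
\end{proof}

\begin{remark}
An element $h\in N\setminus T$ has a non-zero fixed vector in $\fg/\ft$, because $\dim\fg^h\geq\dim\ft>\dim\ft^h$. So the character of $\sum_p(-1)^p\bigwedge^p(\fg/\ft)^\vee$ vanishes on $N\setminus T$. For coherent $\cF$, Corollary~\ref{cor:proj} therefore gives
\begin{align*}
\chi(X_G^{\mathrm{ss}}/G,\cF)=\frac{1}{\lvert W\rvert}\sum_p(-1)^p\chi\bigl(X_T^{\mathrm{ss}}/T,\cF\otimes{\textstyle\bigwedge^p}(\fg/\ft)^\vee\bigr).
\end{align*}
For smooth free quotients, this identity is a case of the integration formula in~\cite{Martin}.
\end{remark}

\section{Proof of Stanley's conjecture}\label{sec:stanley}
In this section, we prove Theorem~\ref{intro:thm1}. We call $V$ \textit{balanced} if there is $u\in\ZZ^n$ with $u>0$ and $\wt(u)=0$. Equivalently, the convex cone spanned by the $\gamma_i$ is a linear space. This is a condition on the action of $T$, and it does not imply that $V$ has a stable point for $G$.

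\subsection{Toric local cohomology in strongly critical weights}
Let $\cD$ be the Weyl algebra generated by $x_i$ and $\partial_i$. The modules $\cH^q$ are $N$-equivariant $\cD$-modules, and $\fg$ acts on them through the natural map $\fg\to\cD$.

The $\cD$-module $\cH^q$ can also be computed from the \v{C}ech complex of monomial generators of $R^T$. This gives a grading
\begin{align*}
\cH^q=\bigoplus_{b\in\ZZ^n}\cH^q[b].
\end{align*}
On $\cH^q[b]$, the operator $x_i\partial_i$ acts by $b_i$ and $T$ acts with weight $\wt(b)$.

The following lemma is due to Stanley~\cite{St82}. We include the short proof by roots of monomials, as in~\cite{BG}.

\begin{lemma}\label{lem:toric}
Suppose that $V$ is balanced, put $d=\dim R^T$, and let $b\in\ZZ^n$ satisfy $\wt(b)\in\Sigma$. Then $\cH^q[b]$ is one-dimensional if $q=d$ and $b<0$, and is zero otherwise.
\end{lemma}
\begin{proof}
Put $\mu=\wt(b)$. Choose a rational vector $a\in(-1,0]^n$ with $\wt(a)=\mu$, and an integer $k>0$ with $ka\in\ZZ^n$. Let $\Lambda_k$ be the lattice of all $u\in\frac1k\ZZ^n$ with $\wt(u)=0$, and let $A$ be the semigroup ring of $\{u\in\Lambda_k:u\geq0\}$. It is normal, and finite over $R^T$.

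Since $V$ is balanced, this semigroup generates $\Lambda_k$, and its interior is given by $u>0$. By the theorems of Hochster and Danilov--Stanley~\cite[Section~6.3]{BH}, the local cohomology of $A$ is concentrated in degree $d$. There it is one-dimensional in each multidegree $u\in\Lambda_k$ with $u<0$, and zero in all other multidegrees.

The multidegrees $u=b'-a$ with $b'\in\ZZ^n$ span a direct summand of the $R^T$-module $A$. We have $b'\geq a$ if and only if $b'\geq0$, so this summand is $R_\mu$. We also have $b'<a$ if and only if $b'<0$, which gives the assertion.
\end{proof}

\subsection{The strongly critical case}
Consider the simple $\cD$-module
\begin{align*}
E:=H^n_{\{0\}}(R)=\cD\big/{\textstyle\sum_i}\cD x_i.
\end{align*}
It is a representation of $G$. As in~\cite{VdB99}, we isolate its contribution among the composition factors of local cohomology.

\begin{prop}\label{prop:strong}
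Suppose that $V$ is balanced and that $\lambda+2\rho\in\Sigma$. Then $M_\lambda$ is Cohen--Macaulay, and
\begin{align*}
H^{\dim R^G}_{\fm_G}(M_\lambda)\cong\Hom_G(U_\lambda,E).
\end{align*}
\end{prop}
\begin{proof}
Since $-\rho=w_0\rho$, each weight $w(\lambda+\rho)-w'\rho$ lies in the convex hull of $W(\lambda+2\rho)$, hence in $\Sigma$. Call a $(\fg,T)$-module $Q$ \textit{negligible} if it has no weight in $\Sigma$. By Lemma~\ref{lem:BGG}, a negligible module satisfies
\begin{align}\label{negl}
H^*(\fg,T;U_\lambda^\vee\otimes Q)=0.
\end{align}
By Lemma~\ref{lem:toric}, the modules $\cH^q$ with $q\neq d$ are negligible.

Let $Q$ be a subquotient of the $\cD$-module $\cH^d$. It is graded by the eigenvalues of the operators $x_i\partial_i$. Both compositions of the maps
\begin{align*}
x_i\colon Q[b]\to Q[b+e_i],\quad\partial_i\colon Q[b+e_i]\to Q[b]
\end{align*}
are multiplication by $b_i+1$. Hence, for every $b<0$, a monomial in the $\partial_i$ maps $Q[-\mathbf{1}]$ isomorphically onto $Q[b]$. As $V$ is balanced, some $b<0$ has $\wt(b)=0\in\Sigma$. Lemma~\ref{lem:toric} now shows that $\cH^d[-\mathbf{1}]$ is spanned by a single non-zero element $z$, and that
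\begin{align}\label{negl2}
Q\text{ is negligible}\quad\Longleftrightarrow\quad Q[-\mathbf{1}]=0.
\end{align}

Let $Q_1\subset\cH^d$ be the sum of all negligible $\cD$-submodules. Let $Q_2$ be the $\cD$-submodule generated by $Q_1$ and the $T$-invariants of $\cH^d$. Both are $N$-stable, and by the preceding paragraph $Q_2=Q_1+\cD z$. The modules $Q_1$ and $\cH^d/Q_2$ are negligible.

The part of degree $-\mathbf{1}$ in $\cD x_iz$ is spanned by $\partial_ix_iz=0$. So $x_iz\in Q_1$ by~(\ref{negl2}). Thus $Q_2/Q_1$ is a non-zero quotient of $E$, and hence is isomorphic to $E$ as a $\cD$-module. The two resulting actions of $N$ on $E$ are compatible with the $\cD$-module structure and agree on $T$. Since the $\cD$-linear automorphisms of $E$ are scalars, there is a character $\varepsilon$ of $W$ such that
\begin{align*}
Q_2/Q_1\cong E\otimes\varepsilon
\end{align*}
as $(\fg,N)$-modules.

By~(\ref{negl}) and Lemma~\ref{lem:rational}, the spectral sequence~(\ref{ss:cov}) has only the row $q=d$, and
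\begin{align*}
E_2^{p,d}\cong\bigl(H^p(G/T)\otimes\varepsilon\bigr)^{\sgn}\otimes\Hom_G(U_\lambda,E).
\end{align*}
A one-dimensional character occurs exactly once in the regular representation. So the first factor is one-dimensional for one value of $p$, and zero for the others. Therefore $M_\lambda$ has local cohomology in at most one degree, where it equals $\Hom_G(U_\lambda,E)$. If $M_\lambda\neq0$, this degree is $\dim R^G$, because $M_\lambda$ is torsion-free.
\end{proof}

\subsection{Weights which do not cancel}
For $J\subset\Pi$, let $\Phi_J$ and $W_J$ be the corresponding root subsystem and Weyl group. We set
\begin{align*}
\sigma_J:=\sum_{\alpha\in\Phi^+\setminus\Phi_J}\alpha,
\end{align*}
so that $\sigma_\emptyset=2\rho$ and $\sigma_\Pi=0$.

\begin{lemma}\label{lem:survive}
For every $J\subset\Pi$, the weight $\lambda+\sigma_J$ has non-zero coefficient in~(\ref{intro:virtual}).
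\end{lemma}
\begin{proof}
By the Weyl character formula, the product~(\ref{intro:virtual}) equals
\begin{align*}
(-1)^m\sum_{w,w'\in W}\sgn(ww')\,e^{w(\lambda+\rho)+w'\rho}.
\end{align*}
Suppose that $w(\lambda+\rho)+w'\rho=\lambda+\sigma_J$. Let $\nu$ be a dominant cocharacter with stabilizer $W_J$. Then $\langle\lambda+\sigma_J,\nu\rangle=\langle\lambda+2\rho,\nu\rangle$. As $\lambda+\rho$ and $\rho$ are regular dominant, this forces $w,w'\in W_J$.

Let $w_J$ be the longest element of $W_J$, and write $w'=vw_J$. We have $\rho=\rho_J+\sigma_J/2$, where $\rho_J$ is the half-sum of the positive roots in $\Phi_J$, and $\sigma_J$ is fixed by $W_J$. The equation becomes
\begin{align*}
\rho_J-w^{-1}v\rho_J=w^{-1}\lambda-\lambda.
\end{align*}
The left side is a sum of positive roots and the right side is a sum of negative roots, so both vanish. Hence $v=w$ and $\sgn(ww')=\sgn(w_J)$. All solutions thus contribute with the same sign, and $(w,w')=(1,w_J)$ is a solution.
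\end{proof}

\subsection{Reduction to the strongly critical case}
By Lemma~\ref{lem:survive}, it is enough to treat the following situation.

\begin{assum}\label{assum}
The module $M_\lambda$ is non-zero, and $\lambda+\sigma_J$ is a critical weight for every $J\subset\Pi$.
\end{assum}

\begin{lemma}\label{lem:balanced}
Under Assumption~\ref{assum}, there is a balanced representation $V_0$ which satisfies Assumption~\ref{assum} and has the same ring $R^G$ and the same module $M_\lambda$ as $V$.
\end{lemma}
\begin{proof}
Let $P$ be the convex cone spanned by the $\gamma_i$. Averaging over $W$ a rational point in the relative interior of the dual cone, we find a central cocharacter $\xi$ which is non-negative on $P$ and vanishes on $P$ exactly along $P\cap(-P)$. Let $V_0^\vee\subset V^\vee$ be the subrepresentation fixed by $\xi$. Its weights span $P\cap(-P)$ as a cone, so $V_0$ is balanced. The subring of $R$ fixed by $\xi$ is $\CC[V_0]$.

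We have $\langle\lambda,\xi\rangle\geq0$ since $M_\lambda\neq0$, and $\langle\lambda,\xi\rangle\leq0$ since $\lambda$ has a witness. So $\langle\lambda,\xi\rangle=0$, and passing to $V_0$ changes neither $R^G$ nor $M_\lambda$. As $\langle\lambda+\sigma_J,\xi\rangle=0$, a witness $a$ for $\lambda+\sigma_J$ has $a_i=0$ whenever $\langle\gamma_i,\xi\rangle>0$. It is therefore also a witness with respect to $V_0$.
\end{proof}

In the rest of this subsection, $V$ is balanced and Assumption~\ref{assum} holds. We decompose $V^\vee$ into irreducible summands, and choose the basis $x_i$ compatibly. Let $I$ be the set of indices $i$ such that $x_i$ spans a one-dimensional summand.

Let $\alpha$ be a root. The regular weight $\lambda+2\rho$ lies in the real span of the $\gamma_j$. Using the symmetry under $W$, we see that
\begin{align}\label{pair}
\langle\gamma_j,\alpha^\vee\rangle>0\quad\text{for some }j.
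\end{align}
Any such $j$ lies outside $I$, and $\gamma_j-\alpha$ is a weight of the same summand. So each root is a difference $\gamma_j-\gamma_{j'}$ with $j,j'\notin I$.

\begin{lemma}\label{lem:halfspace}
For $i\notin I$, there is no real cocharacter $\nu$ of $T$ such that
\begin{align*}
\langle\gamma_i,\nu\rangle>0,\quad\langle\gamma_j,\nu\rangle\leq0\ \text{ for all }j\neq i.
\end{align*}
\end{lemma}
\begin{proof}
Suppose that $\nu$ exists. After applying an element of $W$ to $\nu$ and $\gamma_i$, we may assume that $\nu$ is dominant. Then $\gamma_i+\alpha$ is not a weight of $V^\vee$ for any $\alpha\in\Phi^+$, so $x_i$ is a highest weight vector. As $i\notin I$, the set
\begin{align*}
\Psi:=\{\alpha\in\Phi^+:\langle\gamma_i,\alpha^\vee\rangle>0\}
\end{align*}
is non-empty. For $\alpha\in\Psi$, choose an index $j(\alpha)$ with $\gamma_{j(\alpha)}=\gamma_i-\alpha$.

Since $M_\lambda\neq0$, there is a lowest weight vector $h\in R$ of weight $w_0\lambda$. It is a semi-invariant of the opposite Borel subgroup. This group is connected, so every irreducible factor of $h$ is also a semi-invariant of it. The element $x_i$ is not, and hence does not divide $h$. Thus $h$ contains a monomial $x^{b'}$ with $b'_i=0$. Put
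\begin{align*}
b:=b'+\sum_{\alpha\in\Psi}(e_{j(\alpha)}-e_i).
\end{align*}
Then $b_i<0$, and $b_j\geq0$ for $j\neq i$.

The weight $-w_0\gamma_i$ is dominant, so $-w_0\Psi=\Phi^+\setminus\Phi_J$ for some $J\subset\Pi$. Hence $\wt(b)=w_0(\lambda+\sigma_J)$ is critical. Let $a$ be a witness for it. For $j\neq i$, we have $b_j\geq0\geq a_j$. Pairing the identity $\wt(b-a)=0$ with $\nu$ gives
\begin{align*}
(b_i-a_i)\langle\gamma_i,\nu\rangle=-\sum_{j\neq i}(b_j-a_j)\langle\gamma_j,\nu\rangle\geq0.
\end{align*}
So $b\geq a$, and therefore $b\geq0$. This contradicts $b_i<0$.
\end{proof}

Let $\Lambda$ be the group generated by the $\gamma_j$. It contains $\lambda$ and all the roots.

\begin{lemma}\label{lem:monoid}
For $i\notin I$, the monoid $\Lambda^{(i)}$ generated by the $\gamma_j$ with $j\neq i$ is equal to $\Lambda$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:halfspace} and the Farkas lemma, $\gamma_i$ lies in the cone spanned by the other weights. As $V$ is balanced, this cone is a linear space, and so $\Lambda^{(i)}$ is a group. It remains to show $\gamma_i\in\Lambda^{(i)}$. We may assume that the weight $\gamma_i$ has multiplicity one in $V^\vee$.

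We claim that every root $\alpha$ lies in $\Lambda^{(i)}$. Changing the sign of $\alpha$, we may assume $\langle\gamma_i,\alpha^\vee\rangle\leq0$. By~(\ref{pair}) and Lemma~\ref{lem:halfspace} for $\nu=\alpha^\vee$, at least two indices $j$ satisfy $\langle\gamma_j,\alpha^\vee\rangle>0$. The root vector of weight $-\alpha$ is injective on each weight space with positive pairing. Since $\gamma_i$ has multiplicity one, the two weights cannot both equal $\gamma_i+\alpha$. So for one such $j$, both $\gamma_j$ and $\gamma_j-\alpha$ are weights of $V^\vee$ different from $\gamma_i$. This proves the claim.

Since $i\notin I$, some root vector does not annihilate $x_i$. Hence $\gamma_i$ differs from another weight by a root, and $\gamma_i\in\Lambda^{(i)}$.
\end{proof}

\begin{prop}\label{prop:twist}
There is a character $\eta$ of $G$ such that $\lambda+\eta+2\rho\in\Sigma$ and $M_\lambda\cong M_{\lambda+\eta}$ as $R^G$-modules, up to a shift of the grading.
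\end{prop}
\begin{proof}
Let $a$ be a witness for $\lambda+2\rho$, and let $c\leq0$ be the integer vector with $c_i=\lceil a_i\rceil$. For $i\notin I$, Lemma~\ref{lem:monoid} gives $\lambda+2\rho+\gamma_i\in\Lambda^{(i)}$. So there is an integer vector of weight $\lambda+2\rho$ whose $i$-th coordinate is $-1$ and whose other coordinates are non-negative. It cannot be $\geq a$, hence $a_i>-1$. Thus $c$ is supported on $I$.

The monomial $x^{-c}$ is therefore a semi-invariant of $G$. Let $\eta=-\wt(c)$ be its weight. Then
\begin{align*}
\lambda+\eta+2\rho=\wt(a-c)\in\Sigma.
\end{align*}
The module $M_\lambda$ is the space of vectors in $R_\lambda$ annihilated by $\fn$, and multiplication by $x^{-c}$ commutes with $\fn$. So it is enough to show that $x^{-c}\colon R_\lambda\to R_{\lambda+\eta}$ is bijective. This amounts to the implication
\begin{align}\label{goal}
b\in\ZZ^n,\quad\wt(b)=\lambda,\quad b\geq c\quad\Longrightarrow\quad b\geq0.
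\end{align}

Let $b$ satisfy the hypotheses of~(\ref{goal}). We already know that $b_j\geq0$ for $j\notin I$. Consider the rational cone
\begin{align*}
\mathcal{C}:=\{u\in\RR^n:u\geq0,\ \wt(u)=0\}.
\end{align*}
Let $I_1$ be the set of $i\in I$ for which there is $u\in\mathcal{C}$ with $u_i=0$ and $u_j>0$ for all $j\notin I$. Put $I_2=I\setminus I_1$.

First take $i\in I_1$, and choose such a vector $u$ with integer coordinates. By the remark after~(\ref{pair}), there is $e\in\ZZ^n$ supported outside $I$ with $\wt(e)=2\rho$. For a large integer $k$, the vector $b+e+ku$ has weight $\lambda+2\rho$ and is $\geq c\geq a$. It is therefore non-negative. Its $i$-th coordinate is $b_i$, so $b_i\geq0$.

Now let $a'$ be a witness for $\lambda$, and put $v=b-a'$. Then $\wt(v)=0$, and $v_j\geq0$ for all $j\notin I_2$. We claim that $v\geq0$. Otherwise, choose $u\in\mathcal{C}$ with $u>0$. There is $t\in(0,1)$ such that $u'=(1-t)u+tv$ lies in $\mathcal{C}$ and has a vanishing coordinate $u'_i$. We have $u'_j>0$ for all $j\notin I_2$, so $i\in I_2$. But the same vector $u'$ shows that $i\in I_1$, a contradiction.

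Hence $b\geq a'$. Since $a'$ is a witness, we get $b\geq0$, which proves~(\ref{goal}).
\end{proof}

Putting these results together, we obtain Stanley's conjecture.

\begin{thm}\label{thm:stanley}
Let $V$ be any finite-dimensional representation of $G$. If $\lambda+\sigma_J$ is a critical weight for every $J\subset\Pi$, then $M_\lambda$ is Cohen--Macaulay. In particular, this holds if the character $\chi_\lambda$ is critical.
\end{thm}
\begin{proof}
We may assume $M_\lambda\neq0$, so that Assumption~\ref{assum} holds. By Lemma~\ref{lem:balanced}, we may assume that $V$ is balanced. Proposition~\ref{prop:twist} gives $M_\lambda\cong M_{\lambda+\eta}$ with $\lambda+\eta+2\rho\in\Sigma$, and this module is Cohen--Macaulay by Proposition~\ref{prop:strong}. The last assertion follows from Lemma~\ref{lem:survive}.
\end{proof}

\section{Examples}\label{sec:examples}
In this section, we illustrate the difference between critical and strongly critical characters, and then the range of Theorem~\ref{thm:depth}.

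\subsection{Critical characters which are not strongly critical}
Let $G=\mathrm{GL}_2$ and
\begin{align*}
V^\vee=(\CC^2)^{\oplus k}\oplus\det{}^{-1},\quad\lambda=(l,0),\quad0\leq l\leq k-3.
\end{align*}
Up to the action of $W$, the weights in~(\ref{intro:virtual}) are $\mu=(l,0)$ and $\mu=(l+1,-1)$. In both cases, let $a$ have the coordinate $-\mu_1$ at the weight $(-1,-1)$, the coordinate $0$ at each weight $(1,0)$, and the coordinate $(\mu_2-\mu_1)/k>-1$ at each weight $(0,1)$.

An integer vector $b\geq a$ of weight $\mu$ is non-negative on the first $2k$ variables. Its last coordinate is at least $-\mu_2\geq0$. So $a$ is a witness, and $\chi_\lambda$ is critical. It is not strongly critical, because every point of $\Sigma$ has first coordinate less than $1$. For this choice of $a$, the twist in Proposition~\ref{prop:twist} is $\eta=\det^{-l-1}$.

\subsection{Sums of standard representations}
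Let $G=\mathrm{SL}_r$ and $V^\vee=(\CC^r)^{\oplus k}$ with $k>r\geq2$. This representation has a stable point. We write weights as elements of $\ZZ^r$ modulo $(1,\ldots,1)$.

After omitting any one $\gamma_i$, the remaining weights still generate the weight lattice as a monoid. As in the proof of Proposition~\ref{prop:twist}, every critical weight is then strongly critical. It follows that $\chi_\lambda$ is critical if and only if
\begin{align}\label{ex:stanley}
\lambda_1-\lambda_r\leq k-2r+1.
\end{align}

The toric modules are the Segre products
\begin{align*}
R_\mu=\bigoplus_{j\in\ZZ}H^0\bigl((\mathbb{P}^{k-1})^r,\mathcal{O}(\mu_1+j,\ldots,\mu_r+j)\bigr).
\end{align*}
By the K\"unneth formula, one of these line bundles has intermediate cohomology only if its degrees split into a non-empty set of degrees $\geq0$ and a non-empty set of degrees $\leq-k$. Hence $R_\mu$ is Cohen--Macaulay if $\lvert\mu_i-\mu_{i+1}\rvert\leq k-1$ for all $i$.

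For $\mu=\lambda+\rho-w\rho$, we have $\lvert\mu_i-\mu_{i+1}\rvert\leq\lambda_i-\lambda_{i+1}+r$. By Theorem~\ref{thm:depth}, the module $M_\lambda$ is Cohen--Macaulay whenever
\begin{align}\label{ex:sharp}
\lambda_i-\lambda_{i+1}\leq k-r-1\quad(1\leq i<r).
\end{align}
For $r\geq3$, this condition is strictly weaker than~(\ref{ex:stanley}). By the classification of Raicu--Weyman--Witt~\cite{RWW}, it is exactly the condition for $M_\lambda$ to be Cohen--Macaulay. Thus the criterion in Theorem~\ref{thm:depth} is sharp for this family.

\end{document}
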